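\documentclass[12pt]{amsart}

\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{ThmA}{Theorem 3.3.1}
\newtheorem*{ThmB}{Theorem 4.3.1}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\mcl}{\mathcal}
\newcommand{\mfk}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tame}{\mathrm{tame}}
\newcommand{\arith}{\mathrm{ar}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
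\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dR}{dR}
\DeclareMathOperator{\Spec}{Spec}

\title{On the $p$-adic closure of Hecke orbits in Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $Z$ is a subvariety of positive codimension of a Shimura variety $S$, then the prime-to-$p$ Hecke orbit of $Z$ is nowhere dense in $S(\Cp)$. We also prove that the full Hecke orbit of $Z$ is nowhere dense in $S(L)$ whenever $L$ is a finite extension of the completed field of Puiseux series in $p$. There is no restriction on the Shimura datum or on the prime $p$. When the $\Qp$-simple factors which carry the Hodge cocharacter are anisotropic, we obtain the nowhere density of the full Hecke orbit in $S(\Cp)$.
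\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime, let $(G,X)$ be a Shimura datum whose reflex field $E$ is embedded in $\Qpbar$, and let $S$ be the associated Shimura variety at a sufficiently small level. If $Z$ is a closed subvariety of $S_{\Cp}$, then its Hecke orbit $H(Z)\subset S(\Cp)$ is the union of the images of $Z$ under all Hecke correspondences. Over the complex numbers, the Hecke orbit of a single point is already dense. This paper is about the following question: if $\dim Z<\dim S$, then is $H(Z)$ nowhere dense for the $p$-adic topology? A folklore conjecture, recorded by Fu (see \cite[\S 1]{Fu26a}), predicts that this is so when $S$ is of Hodge type. Each translate of $Z$ is nowhere dense, and the difficulty is to avoid infinitely many of them at once.

Write $G^{\ad}_{\Qp}=G^+\times G^0$, where $G^+$ is the product of the $\Qp$-simple factors on which the Hodge cocharacter is non-trivial. If $\Sigma\subset G(\Qp)$, then let $H_\Sigma(Z)$ be the part of $H(Z)$ coming from the elements of $G(\Af)$ whose component at $p$ lies in $\Sigma$. Using the relative $p$-adic Hodge theory of Liu and Zhu, we prove the following.

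\begin{ThmA}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<\dim S$. If the image of $\Sigma$ in $G^+(\Qp)$ is relatively compact, then $H_\Sigma(Z)$ is nowhere dense in $S(\Cp)$.
\end{ThmA}

Taking $\Sigma=\{1\}$ answers the question for prime-to-$p$ Hecke orbits. The theorem covers Shimura varieties of exceptional type, primes of bad reduction, and points which reduce to the boundary. If $G^+(\Qp)$ is compact, then it answers the question for the full Hecke orbit (corollary \ref{compact}).

In general, the correspondences at $p$ do not split over small balls, and we use the Galois action to control them. Let $L_0$ be the closure in $\Cp$ of $\Qp^{\nr}(p^{1/n}:n\geq 1)$. The absolute Galois group of $L_0$ is a pro-$p$ group, and the union of the finite extensions of $L_0$ is dense in $\Cp$.

\begin{ThmB}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<\dim S$. If $L$ is a finite extension of $L_0$ containing $E$, then $H(Z)\cap S(L)$ is nowhere dense in $S(L)$.
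\end{ThmB}

These results fall short of the whole conjecture. The open sets produced by theorem \ref{full} may shrink as $L$ grows, and we do not prove that $H(Z)$ is nowhere dense in $S(\Cp)$ when $G^+(\Qp)$ is not compact.

The proofs use no integral models. A tannakian argument shows that the Lie algebra of the geometric monodromy group of a ball accounts for all of the Hodge-Tate weight $1$ part of the adjoint representation (proposition \ref{sen}). This bounds the derivatives of the branches of Hecke correspondences, and it also shows that the roots $p^{1/p^j}$ have large degree over the field of definition of these branches. A point with such coordinates then stays away from all of the translates of $Z$ in question.

The first results of this kind come from the theorem of Maulik and Poonen \cite{MP12} on jumping loci. In the case of good reduction, it applies to points and to subvarieties with extra endomorphisms (see the discussion in \cite{Fu26a}). Fu proved in \cite{Fu26a} that $H(Z)$ is nowhere dense on Varshavsky's unitary Shimura varieties, which are uniformized by Drinfeld spaces; corollary \ref{compact} contains this result. It is shown in \cite{Fu26b} that the orbit of an open analytic disc under a $p$-adic group can be dense. Several of our tools are borrowed. The Hodge-Tate norm is the intrinsic norm of \cite{PST}, proposition \ref{sen} is a pointwise form of a principle of geometric Sen theory (see \cite{RC}), and the noetherian bound for the number of zeros is Bautin's \cite{Bau54}. The idea of playing a large Galois orbit against a fixed subvariety appears over global fields in \cite{Pin05} and \cite{ST}, and $S$-arithmetic unipotent flows are applied to Hecke orbits in \cite{RY}.

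\section{Notation and generalities}

\subsection{Notation}
If $F\subset\Qpbar$ is a field containing $\Qp$, then $G_F=\Gal(\Qpbar/F)$ acts continuously on $\Cp$. We let $F^{\nr}$, $F^{\tame}$ and $F^{\ab}$ be the maximal unramified, tamely ramified and abelian extensions of $F$. We fix a compatible system of roots $p^{1/n}$ and a basis of $\Zp(1)$. The Hodge-Tate weight of $\Qp(1)$ is $1$.

We put $d=\dim S$, and we may suppose that $d\geq 1$. For $r\in p^{\Z}$, we let $D(r)$ be the closed polydisc of dimension $d$ and radius $r$. If $h\in G(\Af)$, then $h_p$ and $h^p$ are its components at $p$ and away from $p$.

\subsection{Shimura varieties and Hecke orbits}\label{shimura}
Let $K\subset G(\Af)$ be the level of $S$. By sufficiently small, we mean that $K$ is neat and that its image in $G^{\ad}(\Af)$ lies in a neat compact open subgroup of the form $K_pK^p$, with $K_p$ a pro-$p$ group. Let $\Sh$ be the Shimura variety at infinite level, on which $G(\Af)$ acts on the right by $E$-automorphisms, and let $\pi:\Sh\to S$ be the projection. We put
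\[H_\Sigma(Z)=\{\pi(\wt y) : \wt y\in\Sh(\Cp),\ \pi(\wt yh)\in Z\text{ for some $h\in G(\Af)$ with $h_p\in\Sigma$}\},\]
and $H(Z)=H_{G(\Qp)}(Z)$.

The map from $S$ to the adjoint Shimura variety of level $K_pK^p$ is finite \'etale. It is therefore open on points with values in any complete field, and it sends Hecke orbits into Hecke orbits. Since the inverse image of a nowhere dense set under an open continuous map is nowhere dense, it suffices to treat the adjoint case. \emph{From now on, $G$ is adjoint and $K=K_pK^p$.} The map $\pi$ is then a $K$-torsor.

We fix an $E$-isomorphism $\Cp\simeq\C$, so that $\Sh(\Cp)=G(\Q)\backslash X\times G(\Af)$. A point $[z,a]$ is \emph{Hodge generic} if the Mumford-Tate group of $z$ is $G$. The other points lie above countably many special subvarieties of $S$ of dimension $<d$. If $[z,a]$ is Hodge generic, then the stabilizer of $z$ in $G(\Q)$ is central, hence trivial, and so is the stabilizer of $[z,a]$ in $G(\Af)$.

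For $h\in G(\Af)$, let $S_h$ be the Shimura variety of level $K\cap hKh^{-1}$, and let $\pi_1,\pi_2:S_h\to S$ be the finite \'etale maps induced by $\wt y\mapsto\pi(\wt y)$ and $\wt y\mapsto\pi(\wt yh)$. For each $\wt y$ they give an isomorphism $dh$ from the tangent space at $\pi(\wt y)$ to the tangent space at $\pi(\wt yh)$.

\subsection{$\ell$-adic representations and rational functions}

\begin{Lem}\label{wild}
Let $F/\Qp$ be finite and let $n\geq 1$. There is a finite Galois extension $F'/F$ such that for every $\ell\neq p$, every continuous representation $\rho:G_F\to\GL_n(\Q_\ell)$ is trivial on the absolute Galois group of $F^{\tame}F'^{\ab}$.
\end{Lem}
\begin{proof}
Wild inertia has finite image under $\rho$, so its action does not change if we semi-simplify $\rho$. By Grothendieck's monodromy theorem, each irreducible constituent of $\rho$ over $\ol\Q_\ell$ is an unramified twist of a representation with finite image. We may therefore suppose that $\rho$ has finite image in $\GL_n(\ol\Q_\ell)$. By Jordan's theorem, this image has an abelian subgroup of index at most $J(n)$. Let $F'$ be the compositum of the finitely many extensions of $F$ of degree at most $J(n)$.
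\end{proof}

\begin{Lem}\label{rational}
Let $\tau\in\Cp(u)$ be a quotient of polynomials of degree at most $\delta$, with $\tau(0)=0$. Let $U$ be a connected affinoid in the disc $|u|\leq\rho$ which contains $0$ and no pole of $\tau$. If $|\tau'|\leq C$ on $U$, then $|\tau|\leq C\rho/|\delta!|$ on $U$.
\end{Lem}
\begin{proof}
Consider first a closed disc $|u-a|\leq\rho'$ contained in $U$. Write $\tau-\tau(a)=P/Q=\sum_{n\geq1}c_n(u-a)^n$ in lowest terms with $Q(a)=1$, so that $|Q|=1$ on the disc. The polynomial $P$ is the part of degree $\leq\delta$ of $Q\cdot\sum c_n(u-a)^n$. On this disc we therefore have
\[|\tau-\tau(a)|=|P|\leq\max_{1\leq n\leq\delta}|c_n|\rho'^n\leq C\rho/|\delta!|.\]

Suppose now that $\tau\neq0$ and let $R=\sup_U|\tau|$. The image under $\tau$ of the Berkovich space of $U$ is connected, and it contains $0$ and a point of absolute value $R$. It therefore contains the Gauss point of radius $R$. Let $\eta\in U$ be a point above it. All but finitely many of the residue discs of $\eta$ lie in $U$ and are mapped onto open discs of radius $R$. The first step applied to the closed discs inside one of them gives $R\leq C\rho/|\delta!|$.
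\end{proof}

\section{The monodromy of small balls}

\subsection{Liu and Zhu's theory of de Rham local systems}\label{LZ}
Let $\mfk g=\Lie G\otimes\Qp$, with a fixed $K_p$-invariant norm which we extend to $\mfk g\otimes\Cp$, and let $\mathbf L$ be the $p$-adic local system on $S$ attached to $\mfk g$. A point $\wt x\in\Sh(\Qpbar)$ above $x\in S(F)$ identifies $\mathbf L_x$ with $\mfk g$. The formula $\sigma\wt x=\wt xk(\sigma)$ defines a homomorphism $k:G_F\to K$, whose component $\rho_{\wt x}$ at $p$ gives the action of $G_F$ on $\mathbf L_x$.

We use the following results. By \cite[thms. 1.2, 1.3, 3.9]{LZ17}, the local system $\mathbf L$ is de Rham. Moreover, de Rham local systems on a smooth rigid space are stable under subquotients and tensor operations, and $D_{\dR}$ is a tensor functor from them to filtered vector bundles with integrable connection satisfying Griffiths transversality. It commutes with pullback, and in particular with passage to classical points. By \cite[thm. 5.3.1]{DLLZ23}, this functor sends the local system attached to a representation of $G_{\Qp}$ to the corresponding automorphic bundle, functorially and compatibly with tensor products. Thus $\mcl V=D_{\dR}(\mathbf L)$ is a bundle of Lie algebras, filtered in degrees $-1,0,1$ by the Hodge cocharacter.

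Let $\ol S$ be a smooth projective toroidal compactification of $S$ whose boundary has normal crossings, and let $\mcl T$ be its logarithmic tangent bundle. The canonical extension $\ol{\mcl V}$ is \'etale locally constant as a filtered Lie algebra and carries a logarithmic connection $\nabla$. The Kodaira-Spencer map $\kappa:\mcl T\to\gr^{-1}\ol{\mcl V}$, defined by $\gr\nabla_v=\ad\kappa(v)$, is an isomorphism (see \cite{Mum77} and \cite{Har89}). We measure tangent vectors by means of trivializations of $\mcl T$ on a finite affinoid cover of $\ol S$. Any two norms obtained in this way are equivalent.

For $\wt x\in\Sh(\Qpbar)$ above $x$, the Hodge-Tate decomposition of $\mathbf L_x$ gives a map
\[\theta_{\wt x}:T_xS\otimes\Cp\overset{\kappa}{\longrightarrow}\gr^{-1}\mcl V_x\otimes\Cp\subset\mfk g\otimes\Cp.\]

\begin{Prop}\label{theta}
The maps $\theta_{\wt x}$ have the following properties.
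\begin{itemize}
\item[(i)] The image $\mfk n_{\wt x}$ of $\theta_{\wt x}$ is the weight $1$ part of the Hodge-Tate grading of the Lie algebra $\mfk g\otimes\Cp$. It lies in $\Lie G^+\otimes\Cp$, and its projection to each $\Q$-simple factor of $G$ is non-zero.
\item[(ii)] If $h\in G(\Af)$, then $\theta_{\wt xh}\circ dh=\Ad(h_p)^{-1}\circ\theta_{\wt x}$.
\item[(iii)] There is a constant $C$ such that $C^{-1}|v|\leq|\theta_{\wt x}(v)|\leq C|v|$ for all $\wt x$ and $v$.
\end{itemize}
\end{Prop}
\begin{proof}
Part (i) follows from the description of $\mcl V$, since the Hodge cocharacter is non-trivial on each $\Q$-simple factor. For part (ii), apply $D_{\dR}$ to the isomorphism $\pi_2^*\mathbf L\simeq\pi_1^*\mathbf L$ given by $\Ad(h_p)$.

Part (iii) is the statement that the intrinsic norm is acceptable on $\ol S$, see \cite[\S 8]{PST}. It can be seen as follows. On the pro-Kummer-\'etale site of $\ol S$, the maps $\theta_{\wt x}$ come from a locally split injection $\mcl T\otimes\widehat{\mcl O}(1)\to\mathbf L\otimes\widehat{\mcl O}$, which is the first step of the Hodge-Tate filtration (see \cite{DLLZ23} and \cite[\S 4.2]{RC}). The space $\ol S$ is covered by finitely many affinoid perfectoid objects on which this map and a left inverse are given by matrices, and the entries of these matrices are bounded.
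\end{proof}

\subsection{Flat charts}\label{charts}
Let $F/\Qp$ be a finite extension containing $E$, let $x\in S(F)$, and put $\mfk v=\mcl V_x$. A splitting of the filtration gives an abelian subalgebra $\mfk a$ with $\mfk v=\mfk a\oplus\Fil^0\mfk v$, and we identify $\mfk a$ with $F^d$. Let $\mcl P\to\ol S$ be the scheme of isomorphisms of filtered Lie algebras from $\mfk v$ to $\ol{\mcl V}$. It is a torsor under an algebraic group $P$ with Lie algebra $\Fil^0\mfk v$.

On $\mcl P$, the connection is $d+\ad\omega$ for a logarithmic $1$-form $\omega$ with values in $\mfk v$. Since $\kappa$ is an isomorphism, $\omega$ trivializes the logarithmic tangent bundle of $\mcl P$. Since $\nabla$ is integrable, the vector fields $\omega^{-1}(t)$ with $t\in\mfk a$ commute. Let $e_a(t)\in\ol S$ be the projection of the point reached from $a\in\mcl P$ by the flow of $\omega^{-1}(t)$ at time $1$. Along this flow we have $\omega=dt$. Therefore $e_a^*\mcl V$ is the constant bundle $\mfk v$, with the trivial connection and the filtration $\exp(\ad t)\Fil$.

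Let $\mcl L$ be a very ample line bundle on $\ol S_F$. Since $\ol S$ is proper, there are finitely many affinoid domains $\mcl A_i$ of $\mcl P_{\Cp}$ whose images cover $\ol S(\Cp)$. We may choose them so that some section $\Psi_i\in H^0(\ol S_F,\mcl L)$ has no zero on $\mcl A_i$. Let $\mcl A$ be their disjoint union. Our vector fields are bounded derivations of $\mcl O(\mcl A)$, so for some $r_0$ the flow is a morphism $\mcl A\times D(r_0)\to\mcl A$. It preserves the inverse image of $S$, because the vector fields are logarithmic.

We write $e$ for the map $e_a$ when $a$ is the identity of $\mfk v$. It is defined over $F$, and it is an open immersion on $D(r)$ if $r$ is small. We then call $B=e(D(r))$ a \emph{ball with center $x$}, and we identify $B$ with $D(r)$.

\begin{Lem}\label{flat}
There are constants $C$ and $\delta$ such that the following holds for every $a\in\mcl A(\Cp)$ above a point $s\in S(\Cp)$.
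\begin{itemize}
\item[(i)] At each point of $D(r_0)$, we have $|v|\leq C|de_a(v)|$.
\item[(ii)] Let $f:(B,x)\to(S,s)$ be a germ of analytic map such that $f^*\mcl V\simeq\mcl V$, compatibly with the brackets, the connections and the filtrations. Then $f=e_a\circ\tau$ with $\tau=(P_1/Q,\ldots,P_d/Q)$, where $P_1,\ldots,P_d,Q$ are polynomials of degree at most $\delta$ without common factor, $P_i(0)=0$ and $Q(0)=1$.
\end{itemize}
\end{Lem}
\begin{proof}
The vector fields $\omega^{-1}(t)$, for $t$ in the basis of $\mfk a$, project to a basis of the pullback of $\mcl T$ to the affinoid $\mcl A$. This proves (i).

In particular $e_a$ is \'etale, so that $f=e_a\circ\tau$ for a germ $\tau$ with $\tau(0)=0$. In the horizontal trivializations, the isomorphism $\mcl V\simeq f^*\mcl V$ is a constant $g\in P(\Cp)$, and
\[\exp(\ad\tau(t))\Fil=g\exp(\ad t)\Fil.\]
The map $t\mapsto\exp(\ad t)\Fil$ is an open immersion of $\mfk a$ into the flag variety. Hence $\tau(t)$ is a rational function of $(g,t)$ which is regular along $P\times\{0\}$, and its degree in $t$ is bounded.
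\end{proof}

\subsection{The Hodge-Tate weights of the monodromy group}\label{monodromy}
Let $B=D(r)$ be a ball with center $x\in S(F)$. If $\wt y\in\Sh(\Cp)$ lies above $y\in B$, then let $\Gamma(B,\wt y)\subset K_p$ be the image of $\pi_1(B_{\Cp},y)$. It is a compact $p$-adic Lie group, and is therefore topologically finitely generated.

We fix $\wt x$ above $x$. For $r'\leq r$, let $\wt B(r')$ be the connected component through $\wt x$ of the inverse image of $D(r')_{\Cp}$ in $\Sh$, that is, the inverse limit of these components at finite levels. We put $\wt B=\wt B(r)$ and $\Gamma=\Gamma(B,\wt x)$, so that $\Gamma=\Gamma(B,\wt y)$ for all $\wt y\in\wt B$. The image $\Gamma^{\arith}$ of $\pi_1(B_F,x)$ in $K_p$ is $\Gamma\cdot\rho_{\wt x}(G_F)$, and it normalizes $\Gamma$.

\begin{Prop}\label{sen}
If $\wt y\in\wt B(\Qpbar)$, then $\mfk n_{\wt y}\subset\Lie\Gamma\otimes\Cp$. In other words, $1$ is not a Hodge-Tate weight of $\rho_{\wt y}$ acting on $\mfk g/\Lie\Gamma$.
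\end{Prop}
\begin{proof}
We may enlarge $F$ so that $y=\pi(\wt y)$ is in $B(F)$. Let $M$ and $N$ be the Zariski closures of $\Gamma^{\arith}$ and $\Gamma$ in $G_{\Qp}$. Every representation $W$ of $M$ is a subquotient of a tensor construction on $\mfk g$, and therefore defines a de Rham local system on $B$. Let $v\in T_yS$. Through the Hodge-Tate decomposition at $y$, the operator $\gr\nabla_v$ acts on $W\otimes\Cp$. This action is functorial in $W$ and satisfies the Leibniz rule on tensor products, so it comes from an element of $\Lie M\otimes\Cp$. Taking $W=\mfk g$ shows that this element is $\theta_{\wt y}(v)$.

If $W$ is a representation of $M/N$, then its local system is pulled back from $F$. Its filtered connection is then constant, and $\gr\nabla_v=0$. Therefore $\mfk n_{\wt y}\subset\Lie N\otimes\Cp$.

We have $(\Ad(\gamma)-1)\Lie\Gamma^{\arith}\subset\Lie\Gamma$ for all $\gamma\in\Gamma$, hence for all $\gamma\in N$, and so $[\Lie N,\Lie\Gamma^{\arith}]\subset\Lie\Gamma$. It follows that $G_F$ acts on $\Lie N/\Lie\Gamma$ through a finite group. This quotient has no weight $1$ part, which proves the proposition.
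\end{proof}

Let $F'$ be given by lemma \ref{wild} for $n=\dim G$, let $F_\Gamma$ be the fixed field of $\rho_{\wt x}^{-1}(\Gamma)$, and put $\Omega=F^{\tame}F'^{\ab}F_\Gamma$. Since $G$ acts faithfully on its Lie algebra, $G_\Omega$ moves $\wt x$ through the subgroup $\Gamma\times\{1\}$ of $K_pK^p$.

\begin{Cor}\label{kummer}
If $\Omega'/\Omega$ is finite, then $[\Omega'(p^{1/p^j}):\Omega']$ tends to infinity with $j$.
\end{Cor}
\begin{proof}
The field $\Omega_0=F'^{\ab}F_\Gamma$ contains $F^{\nr}$ and $\mu_{p^\infty}$. Hence $\Omega/\Omega_0$ has degree prime to $p$, and $\Gal(\Omega_0(p^{1/p^\infty})/\Omega_0)$ is a closed subgroup of $\Zp(1)$. It suffices to show that this subgroup is not trivial.

Suppose that it is. The commutator subgroup of $\Gal(F'(\mu_{p^\infty},p^{1/p^\infty})/F')$ is open in $\Zp(1)$. It is a quotient of the closed commutator subgroup of $\Gal(\Omega_0/F')$, which acts trivially on $F'^{\ab}$ and therefore embeds in $\Gal(F_\Gamma/F)=\Gamma^{\arith}/\Gamma$. These maps commute with conjugation by $G_{F'}$. Thus $\Qp(1)$ is a subquotient of the representation $\mfk g/\Lie\Gamma$ of $G_{F'}$, which contradicts proposition \ref{sen}.
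\end{proof}

\section{Hecke correspondences which are bounded at $p$}

\subsection{Branches of Hecke correspondences}
We keep the notation of paragraph \ref{monodromy}. If $\wt y$ lies above $B$ and $h\in G(\Af)$, then we put
\[\deg_B(\wt y,h)=[\Gamma(B,\wt y):\Gamma(B,\wt y)\cap h_pK_ph_p^{-1}].\]
We have $\deg_B(\wt yk,h)=\deg_B(\wt y,kh)$ for $k\in K$, and this number does not increase when $B$ is replaced by a ball contained in it. We say that $h$ is \emph{$C$-bounded} if $dh$ has norm at most $C$ at every point of $\wt B(\Qpbar)$.

\begin{Lem}\label{bounded}
For each $N$ there is a constant $C$ such that $h$ is $C$-bounded whenever $\deg_B(\wt x,h)\leq N$ or $h_p\in G^0(\Qp)$.
\end{Lem}
\begin{proof}
By (ii) and (iii) of proposition \ref{theta}, it suffices to bound the norm of $\Ad(h_p)^{-1}$ on the spaces $\mfk n_{\wt y}$. If $h_p\in G^0(\Qp)$, then $h_p$ acts trivially on them by (i).

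Let $\Gamma_N$ be the intersection of the finitely many open subgroups of $\Gamma$ of index at most $N$, and choose $\gamma_1,\ldots,\gamma_m\in\Gamma_N$ whose logarithms form a basis of $\Lie\Gamma$. If $\deg_B(\wt x,h)\leq N$, then $h_p^{-1}\gamma_ih_p\in K_p$, so that $\Ad(h_p)^{-1}\log\gamma_i$ lies in the compact set $\log K_p$. The norm of $\Ad(h_p)^{-1}$ on $\Lie\Gamma\otimes\Cp$ is therefore bounded, and we conclude by proposition \ref{sen}.
\end{proof}

\begin{Prop}\label{extension}
For each $C$ there is a radius $r_1\leq r$ with the following property. If $h$ is $C$-bounded, then there are a point $a\in\mcl A(\Cp)$ and polynomials $P_1,\ldots,P_d,Q$ of degree at most $\delta$ such that:
\begin{itemize}
\item[(i)] $Q(0)=1$, and on $D(r_1)$ we have $|Q|=1$ and $|P_i|\leq r_0$;
\item[(ii)] the map $f_h=e_a\circ(P_1/Q,\ldots,P_d/Q)$ satisfies $\pi(\wt yh)=f_h(\pi(\wt y))$ for all $\wt y\in\wt B(r_1)$.
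\end{itemize}
\end{Prop}
\begin{proof}
Let $b$ be the image of $\wt x$ in $S_h$ and let $a\in\mcl A(\Cp)$ lie above $\pi_2(b)$. The germ of $\pi_2\circ\pi_1^{-1}$ defined by $b$ has the form $e_a\circ\tau$, with $\tau=(P_i/Q)_i$ as in lemma \ref{flat}. We first continue $\tau$ along lines.

Let $\rho\leq r$ and let $v\in\Qpbar^d$ have norm $1$. Consider the affinoid of those $u$ with $|u|\leq\rho$ at which $\tau(uv)$ has no pole and $|\tau(uv)|\leq r_0$, and let $U$ be its connected component containing $0$. We embed $U$ in $B$ by $u\mapsto uv$, and we let $U_h$ be the connected component of $\pi_1^{-1}(U)$ through $b$. The maps $\pi_2$ and $e_a\circ\tau\circ\pi_1$ from $U_h$ to $S$ agree near $b$, and so they agree everywhere.

Every point of $U(\Qpbar)$ lifts to a point of $U_h$, which in turn lifts to $\wt B(\Qpbar)$. Since $h$ is $C$-bounded, part (i) of lemma \ref{flat} gives $|\frac{d}{du}\tau(uv)|\leq C'$ on $U$, where $C'$ does not depend on $h$, $v$ or $\rho$. Choose $\rho$ such that $C'\rho/|\delta!|<r_0$. By lemma \ref{rational}, we have $\sup_U|\tau(uv)|<r_0$. Hence $U$ is open and closed in the Berkovich disc of radius $\rho$, and is equal to it.

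If $\tau_n$ is the homogeneous part of degree $n$ of the Taylor series of $\tau$, then we have shown that $|\tau_n(v)|\rho^n\leq r_0$ for all such $v$. The series therefore converges on $D(r_1)$, where $r_1=|p|\rho$, and it is bounded by $r_0$ there. The polynomial $Q$ has no zero on $D(r_1)$, for otherwise one of its irreducible factors would divide all of the $P_i$. Thus $|Q|=1$ on $D(r_1)$, which gives (i). Finally, $\pi_2$ and $f_h\circ\pi_1$ agree near $b$, hence on the component of $\pi_1^{-1}(D(r_1))$ through $b$, and this is (ii).
\end{proof}

\begin{Cor}\label{split}
If the radius of $B$ is small enough, then the image of $\pi_1(B_{\Cp},x)$ in $K$ is contained in $hKh^{-1}$ for all $h\in G^0(\Qp)\times G(\Af^p)$.
\end{Cor}
\begin{proof}
By lemma \ref{bounded}, proposition \ref{extension} applies to all such $h$ with the same $r_1$. By Baire's theorem, $\wt B(r_1)$ has a Hodge generic point $\wt y$. If $\gamma\in K$ stabilizes $\wt B(r_1)$, then $\pi(\wt y\gamma h)=f_h(\pi(\wt y))=\pi(\wt yh)$. The stabilizer of $\wt y$ is trivial, and so $\gamma h\in hK$.
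\end{proof}

\subsection{Avoiding the branches of bounded degree}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<d$. Let $H_{B,N}(Z)$ be the set of those $y\in B(\Cp)$ which have a lift $\wt y$ such that $\pi(\wt yh)\in Z$ and $\deg_B(\wt y,h)\leq N$ for some $h\in G(\Af)$.

\begin{Prop}\label{avoid}
For each $N$, there is a point of $B(F(p^{1/p^\infty}))$ which has a neighborhood in $B(\Cp)$ disjoint from $H_{B,N}(Z)$.
\end{Prop}
\begin{proof}
In this proof, $h$ runs over the elements such that $\deg_B(\wt x,h)\leq N$. Let $r_1$ and $f_h$ be given by lemma \ref{bounded} and proposition \ref{extension}. Since any lift of a point of $D(r_1)$ can be moved into $\wt B(r_1)$ by an element of $K$, the set $H_{B,N}(Z)\cap D(r_1)$ is contained in the union of the $f_h^{-1}(Z)$.

Choose a section $\Phi\in H^0(\ol S_{\Cp},\mcl L^m)$ which vanishes on $Z$ and on no component of $\ol S_{\Cp}$. Put $g_h=(\Phi/\Psi_i^m)\circ f_h$, where $\mcl A_i$ contains the point $a$ used to define $f_h$. This is an analytic function on $D(r_1)$, and it is non-zero because $f_h$ is \'etale. We must find a small polydisc on which no $g_h$ vanishes.

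We first give a lower bound for $g_h$ on suitable finite sets. Multiply the coordinates by a power of $p$, so that $D(|p|r_1)$ becomes the unit polydisc. Consider the tuples $\lambda=(a,P_1,\ldots,P_d,Q)$, where $a\in\mcl A$, the polynomials have degree at most $\delta$, $Q(0)=1$, and $|Q|\leq1$ and $|P_i|\leq r_0$ on $D(r_1)$. They are the points of an affinoid $\mcl A'$. For all of them, $|Q|=1$ on the unit polydisc. The $g_h$ are therefore specializations of a single series $\sum_\alpha c_\alpha t^\alpha$ whose coefficients $c_\alpha\in\mcl O(\mcl A')$ are bounded. The ideal generated by the $c_\alpha$ is closed, and it is generated by those with $|\alpha|\leq n_0$ for some $n_0$. By the open mapping theorem, there is a constant $C_1$ such that
\[|c_\alpha(\lambda)|\leq C_1\max_{|\beta|\leq n_0}|c_\beta(\lambda)|\quad\text{for all $\alpha$ and $\lambda$.}\]
Let $q=p^{2d+1}$, replace $g_h(t)$ by $g_h(qt)$, and let $\|\cdot\|$ be the Gauss norm. The terms of $g_h$ of degree greater than $n$ now have norm at most $C_1|q|^{n+1-n_0}\|g_h\|$. We fix $n$ so large that $C_1|q|^{n+1-n_0}<c$, where $c=|p|^{2dn}$.

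Say that a non-empty finite subset $Y$ of the unit polydisc is a \emph{grid} if for each $i$, and for each value taken on $Y$ by $(t_1,\ldots,t_{i-1})$, the coordinate $t_i$ takes at least $n+1$ values above it at mutual distances $\geq|p|^2$. By Lagrange interpolation, applied to one variable at a time starting from the last, a polynomial $g$ of degree at most $n$ satisfies $\max_Y|g|\geq c\|g\|$. Applying this to the part of $g_h$ of degree at most $n$, we get
\begin{equation}\label{remez}\tag{$*$}
\max_{t\in Y}|g_h(t)|\geq c\|g_h\|\quad\text{for all $h$ and all grids $Y$.}
\end{equation}

We now use the Galois action. Let $\Gamma_N$ be as in the proof of lemma \ref{bounded}, and let $\Omega'$ be the finite extension of $\Omega$ such that $G_{\Omega'}=G_\Omega\cap\rho_{\wt x}^{-1}(\Gamma_N)$. The group $G_{\Omega'}$ fixes the image of $\wt x$ in every $S_h$, and therefore commutes with every $f_h$. Let $\Lambda$ be its fixed field in $\Cp$. Write $\Phi=\sum_ju_j\Phi_j$, where the $\Phi_j$ are defined over $\Lambda$ and the $u_j\in\Cp$ are linearly independent over $\Lambda$. Then $g_h=\sum_ju_jg_{h,j}$, where the $g_{h,j}$ have coefficients in $\Lambda$. All norms on a finite-dimensional vector space over the complete field $\Lambda$ are equivalent, so there is a constant $C_2$, independent of $h$, such that $\|g_{h,j}\|\leq C_2\|g_h\|$.

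Choose a finite extension $\Omega''/\Omega'$ such that $|\sigma u_j-u_j|<c/C_2$ for all $j$ and all $\sigma\in G_{\Omega''}$. For such $\sigma$ and for $t$ in the unit polydisc, we have
\[|g_h(\sigma t)-\sigma(g_h(t))|=\Big|\sum_j(u_j-\sigma u_j)g_{h,j}(\sigma t)\Big|<c\|g_h\|.\]
By corollary \ref{kummer}, there is a point $t_0=(p^{1/p^{j_1}},\ldots,p^{1/p^{j_d}})$ each of whose coordinates has degree greater than $n$ over the field generated by $\Omega''$ and the preceding coordinates. Two distinct conjugates of $p^{1/p^j}$ are at distance at least $|p|^2$, so the orbit of $t_0$ under $G_{\Omega''}$ is a grid. Together with \eqref{remez}, the last inequality gives $|g_h(t_0)|\geq c\|g_h\|$ for all $h$. Hence no $g_h$ vanishes at a point $t$ with $|t-t_0|<c$.
\end{proof}

\subsection{Nowhere density over $\Cp$}

\begin{Thm}\label{primetop}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<\dim S$. If the image of $\Sigma$ in $G^+(\Qp)$ is relatively compact, then $H_\Sigma(Z)$ is nowhere dense in $S(\Cp)$.
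\end{Thm}
\begin{proof}
We may replace $\Sigma$ by $K_p\Sigma$. Since $S(\Qpbar)$ is dense in $S(\Cp)$, every non-empty open set contains a ball $B$ to which corollary \ref{split} applies. If $y\in H_\Sigma(Z)\cap B$, then $y$ has a lift $\wt y\in\wt B$ such that $\pi(\wt yh)\in Z$ for some $h$ with $h_p\in\Sigma$. Write $h_p=h^0h^+$ with $h^0\in G^0(\Qp)$ and $h^+\in G^+(\Qp)$. We have $(h^0)^{-1}\Gamma h^0\subset K_p$, so that
\[\deg_B(\wt y,h)\leq[K_p:K_p\cap h^+K_p(h^+)^{-1}].\]
The right side is bounded by some $N$, because $h^+$ stays in a compact set. Thus $H_\Sigma(Z)\cap B\subset H_{B,N}(Z)$, and we conclude by proposition \ref{avoid}.
\end{proof}

\begin{Cor}\label{compact}
If $G^+(\Qp)$ is compact and $\dim Z<\dim S$, then $H(Z)$ is nowhere dense in $S(\Cp)$.
\end{Cor}

In the situation of \cite{Fu26a}, the group $G^+(\Qp)$ is a product of projective unit groups of division algebras. The corollary requires no condition on the invariants of these algebras or on the signatures at infinity.

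\section{The full Hecke orbit}

\subsection{A local irreducibility lemma}
In this paragraph, $k$ is a complete discretely valued field of characteristic $0$ containing $\mu_p$, whose residue field $\mathbf k$ is algebraically closed of characteristic $p$. We put $R=\mcl O_k[[t_1,\ldots,t_d]]$.

\begin{Lem}\label{hilbert}
Let $\Pi$ be a finitely generated pro-$p$ quotient of $\pi_1(\Spec R[1/p])$. There are a finite tamely ramified extension $k'/k$ and a point $a\in(\mfk m_{k'})^d$ such that the induced map $\Gal(\ol k/k')\to\Pi$ is surjective.
\end{Lem}
\begin{proof}
It suffices that each of the finitely many non-trivial homomorphisms $\Pi\to\Z/p\Z$ remain non-trivial. The ring $R[1/p]$ is factorial, so by Kummer theory we are given finitely many units $u$ which are not $p$-th powers, and we need that no $u(a)$ be a $p$-th power in $k'$.

Let $\varpi$ be a uniformizer of $k$, let $e_k$ be the valuation of $p$, and put $m=pe_k/(p-1)$. If $u\in\varpi^iR^\times$ with $p\nmid i$, then any choice of $k'$ and $a$ will do. Otherwise, we may suppose that $u\in R^\times$. If its reduction in $\mathbf k[[t]]$ is not a $p$-th power, put $j=0$ and $g=u$. If it is one, then we may suppose that $u=1+\varpi^jg$ with $j>0$ and $\ol g\neq0$. We have $j<m$, because $R$ is strictly henselian and so $1+\varpi^mR$ consists of $p$-th powers. If $p\mid j$ and $\ol g=\ol w^p$, then dividing $u$ by $(1+\varpi^{j/p}w)^p$ increases $j$. In all cases, we may therefore suppose that $T^j\ol g(t)$ is not a $p$-th power in $\mathbf k[[T,t]]$.

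We claim that the set of those $\varphi\in(T\mathbf k[[T]])^d$ such that $T^j\ol g(\varphi)$ is not a $p$-th power is open and dense. It is clearly open. If $\ol g$ is a $p$-th power, then $p\nmid j$ and the condition is that $\ol g(\varphi)\neq0$, which holds on a dense set. Otherwise, some $\partial_i\ol g$ is non-zero, and for a dense set of $\varphi$ the series $T^j\partial_i\ol g(\varphi)$ has finite order $\nu$. Adding $T^n$ to $\varphi_i$, with $n$ large and $p\nmid n+\nu$, changes $T^j\ol g(\varphi)$ by a series of order $n+\nu$. The old and the new series are then not both $p$-th powers, which proves the claim.

Choose a tuple of polynomials $\varphi$ which is suitable for all $u$. Let $e\equiv1\bmod p$ be large, let $k'=k(\varpi')$ with $\varpi'^e=\varpi$, and let $a$ lift $\varphi$ under the isomorphism $\mcl O_{k'}/\varpi=\mathbf k[T]/T^e$ which sends $\varpi'$ to $T$. Suppose that $u(a)$ is a $p$-th power. If $j=0$, then $\ol g(\varphi)$ is a $p$-th power modulo $T^e$, which is false for large $e$. If $j>0$, write $u(a)=(1+w)^p$ and let $n$ be the order of $\ol g(\varphi)$. The valuation of $u(a)-1$ in $k'$ is $ej+n<em$, so this is also the valuation of $w^p$, and $p\mid j+n$. The valuation of $u(a)-1-w^p$ is at least $ee_k+ej/p\geq ej+e/2$. Hence $T^j\ol g(\varphi)$ is a $p$-th power modulo $T^{\lfloor e/2\rfloor}$, which is again false for large $e$.
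\end{proof}

\subsection{Unipotent orbits in a subvariety}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<d$. Each decomposition $G=G_1\times G'$ over $\Q$ with $G_1\neq1$ gives a smooth map from $S$ to a Shimura variety $S'$ for $G'$, with $\dim S'<d$. Let $Z'$ be the Zariski closure of the set of points of $S'$ whose fiber has a component contained in $Z$. Then $Z'$ is empty or $\dim Z'<\dim S'$. We let $Z^\natural$ be the union of the inverse images in $S$ of the finitely many $Z'$.

\begin{Prop}\label{ratner}
Let $\Gamma_0$ be a closed subgroup of $K_p$. There is an integer $N$ with the following property. If $\wt y\in\Sh(\Cp)$ is Hodge generic, and if $h\in G(\Af)$ is such that $\pi(\wt yh)\notin Z^\natural$ and $\pi(\wt y\gamma h)\in Z$ for all $\gamma\in\Gamma_0$, then $[\Gamma_0:\Gamma_0\cap h_pK_ph_p^{-1}]\leq N$.
\end{Prop}
\begin{proof}
Suppose that the index tends to infinity along a sequence $(\wt y_n,h_n)$, and put $\wt s_n=\wt y_nh_n$. The maps $\Ad(h_{n,p})^{-1}$ are unbounded on $\Lie\Gamma_0$, for otherwise a fixed open subgroup of $\Gamma_0$ would be conjugated into $K_p$ by all of the $h_{n,p}$. After passing to a subsequence, there are $b_0\in\Lie\Gamma_0$ and integers $j_n\to\infty$ such that $\Ad(h_{n,p})^{-1}p^{j_n}b_0$ converges to some $b\neq0$. The eigenvalues of $p^{j_n}\ad b_0$ tend to $0$, so that $b$ is nilpotent. Put $u(t)=\exp(tb)$ for $t\in\Qp$.

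For fixed $t$ and large $n$, the element $\exp(tp^{j_n}b_0)$ lies in $\Gamma_0$. Its conjugate by $h_{n,p}$ tends to $u(t)$, because by the Cayley-Hamilton theorem the exponential is continuous on matrices with small eigenvalues. Since $K_p$ is open, we get $\pi(\wt s_nu(t))\in Z$ for all large $n$.

Let $k_1\subset\C$ be a countable algebraically closed field over which $Z$ and $Z^\natural$ are defined. Consider the following conditions on a point $\wt s$ of the scheme $\Sh_{k_1}$: that $\pi(\wt su(t))\in Z$, for each $t\in\Qp$; that $\pi(\wt s)\notin Z^\natural$; and that $\pi(\wt s)\notin Y$, for each special subvariety $Y$ of dimension $<d$. Each of them is constructible, and any finite number of them are satisfied by some $\wt s_n$. The constructible topology is compact, so they have a common solution, whose countable residue field embeds in $\C$ over $k_1$. We obtain a Hodge generic point $\wt s=[z,a]\in\Sh(\C)$ such that $\pi(\wt s)\notin Z^\natural$ and $\pi(\wt su(\Qp))\subset Z$.

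The group $\Delta=G(\Q)\cap a^pK^p(a^p)^{-1}$ is an arithmetic lattice in $G(\R)\times G(\Qp)$. The continuous map
\[\Delta\backslash(G(\R)\times G(\Qp))\to S(\C),\qquad(g_\infty,g_p)\mapsto\pi([g_\infty z,g_pa]),\]
sends the orbit of the identity under the unipotent group $U=a_pu(\Qp)a_p^{-1}$ into $Z$. We apply the theorem of Ratner and Margulis-Tomanov (\cite{Rat95}, \cite{MT94}), in the form of \cite[thm. 1]{Tom00}. It says that the closure of this orbit is the orbit of a subgroup of finite index of $M(\R)\times M(\Qp)$, for a connected $\Q$-subgroup $M\subset G$ with $U\subset M(\Qp)$. In particular, if $M(\R)^\circ$ is the identity component of $M(\R)$, then $\pi([M(\R)^\circ z,a])\subset Z$.

If $M(\R)^\circ$ fixed $z$, then $M$ would centralize the Mumford-Tate group $G$ of $z$, and would be trivial. Therefore $M(\R)^\circ z$ is a connected semi-algebraic real analytic manifold of positive dimension in the inverse image of $Z$. Such a set lies in an irreducible complex algebraic subvariety of this inverse image \cite[lemma 4.1]{PT13}, and the maximal such subvarieties are weakly special by the Ax-Lindemann theorem \cite{KUY16}. A weakly special subvariety of positive dimension through a Hodge generic point is a component of a fiber of one of the maps $S\to S'$. Thus $\pi(\wt s)\in Z^\natural$, which is a contradiction.
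\end{proof}

\subsection{Nowhere density over Puiseux fields}

\begin{Thm}\label{full}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<\dim S$. If $L$ is a finite extension of $L_0$ containing $E$, then $H(Z)\cap S(L)$ is nowhere dense in $S(L)$.
\end{Thm}
\begin{proof}
The Hecke translates of a point of $S(L)$ are algebraic over $L$. Replacing $Z$ by the Zariski closure of its points which are algebraic over $L$, and then by the union of its conjugates, we may suppose that $Z$ is defined over $L$. We argue by induction on $d$. The maps $S(L)\to S'(L)$ are open, so $H(Z^\natural)\cap S(L)$ is nowhere dense. It is therefore enough to show that a non-empty open set $\mcl U\subset S(L)$ which is disjoint from $H(Z^\natural)$ has a non-empty open subset disjoint from $H(Z)$.

The points of $S(L\cap\Qpbar)$ are dense in $S(L)$. Among the balls $B$ which have such a point $x$ as center and satisfy $B(L)\subset\mcl U$, choose one for which $\dim\Gamma$ is minimal. Shrink it so that corollary \ref{split} applies. We choose the finite extension $F\subset L$ of $\Qp$ large enough that $x\in S(F)$ and that $L$ is the closure of $F^{\tame}(p^{1/p^\infty})$. Let $F'$ be as in paragraph \ref{monodromy}, and let $\mcl G$ be the absolute Galois group of $F^{\tame}F'^{\ab}(p^{1/p^\infty})$.

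If $\wt y\in\wt B$ lies above a point of $B(L)$ and if $\sigma\in\mcl G$, then $\sigma\wt y=\wt yk(\sigma)$ with $k(\sigma)\in K$. Let $I(\wt y)\subset K_p$ be the group formed by the $k(\sigma)_p$. By lemma \ref{wild}, $\sigma$ fixes the image of $\wt x$ in $\Sh/K_p$, so that $k(\sigma)^p$ lies in the image of $\pi_1(B_{\Cp},x)$ in $K^p$. By corollary \ref{split}, all conjugates of $k(\sigma)^p$ lie in $K^p$. Since $Z$ is defined over $L$, we get for all $h\in G(\Af)$ that
\begin{equation}\label{orbit}\tag{$**$}
\pi(\wt yh)\in Z\quad\Longrightarrow\quad\pi(\wt y\gamma h)\in Z\text{ for all }\gamma\in I(\wt y).
\end{equation}

We now show that there are a non-empty open set $\mcl U_1\subset B(L)$ and an open subgroup $\Gamma_0\subset\Gamma$ such that $I(\wt y)\supset\Gamma_0$ for all $\wt y\in\wt B$ above $\mcl U_1$. Let $k$ be the completion of a finite tame extension of $F^{\nr}$ containing $\mu_p$, chosen so that the Galois group $\Theta$ of $kF'^{\ab}(p^{1/p^\infty})/k$ is a pro-$p$ group. This is a $p$-adic Lie group. Let $R$ be the ring of functions over $k$ which are bounded by $1$ on the open polydisc of radius $r$, and let $\Pi$ be the image of $\pi_1(\Spec R[1/p])$ in $K_p\times\Theta$. Lemma \ref{hilbert} gives a point $x_1\in B(k')\subset B(L)$ of the open polydisc at which $\Gal(\ol k/k')$ maps onto $\Pi$. We take a lift $\wt x_1\in\wt B$ as base point. Tame extensions of $k$ have degree prime to $p$, so $I(\wt x_1)$ is the kernel $\Pi_0$ of $\Pi\to\Theta$.

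Let $B'$ be a closed polydisc around $x_1$ inside the open polydisc. Its geometric monodromy group $\Gamma'\subset K_p$ at $\wt x_1$ is contained in $\Pi_0\cap\Gamma$. A finite \'etale cover splits over small polydiscs, so we may choose $B'$ such that $\Gamma'$ lies in the Frattini subgroup of $\Pi_0$. Let $\wt y$ be a point of the component of $\pi^{-1}(B')$ through $\wt x_1$ which lies above $B'(L)$. For $\sigma\in\mcl G$, the elements $k(\sigma)_p$ attached to $\wt y$ and to $\wt x_1$ differ by an element of $\Gamma'$. Hence $I(\wt y)=\Pi_0\supset\Gamma'$. By the minimality of $\dim\Gamma$, the group $\Gamma'$ is open in $\Gamma$. We may therefore take $\mcl U_1=B'(L)$, and for $\Gamma_0$ the intersection of the conjugates of $\Gamma'$ in $\Gamma$.

Next, we show that every $\wt y=[z,a]\in\wt B$ above $\mcl U_1$ is Hodge generic. Let $M$ be the Mumford-Tate group of $z$ and let $\mfk m=\Lie M$. By the functoriality of canonical models, an open subgroup of $I(\wt y)$ lies in $a_p^{-1}M(\Qp)a_p$. Proposition \ref{sen} then shows that $\mfk n=\Ad(a_p)\mfk n_{\wt x}$ is contained in $\mfk m\otimes\Cp$. Since $M$ is reductive, we have $\Lie G=\mfk m\oplus\mfk m^\perp$ for the Killing form. The space $\mfk n^\perp$ is the sum of the parts of weights $0$ and $1$ of a grading, and so it normalizes $\mfk n$. It contains $\mfk m^\perp$, and therefore
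\[[\mfk n,\mfk m^\perp]\subset\mfk n\cap(\mfk m^\perp\otimes\Cp)=0.\]
The centralizer of $\mfk m^\perp$ in $\mfk m$ is an ideal of $\Lie G$ which is defined over $\Q$, and its extension to $\Cp$ contains $\mfk n$. By (i) of proposition \ref{theta}, it is all of $\Lie G$, and $M=G$.

By \eqref{orbit} and proposition \ref{ratner}, there is now an integer $N$ such that $H(Z)\cap\mcl U_1\subset H_{B,N}(Z)$. Let $B_1\subset B$ be a ball with center in $S(L\cap\Qpbar)$ such that $B_1(L)\subset\mcl U_1$. We have $H_{B,N}(Z)\cap B_1\subset H_{B_1,N}(Z)$. Proposition \ref{avoid} gives a point of $B_1(L)$ with a neighborhood disjoint from $H_{B_1,N}(Z)$, and the $L$-points of this neighborhood do not lie in $H(Z)$.
\end{proof}

\begin{Cor}
Let $Z\subset S_{\Cp}$ be a closed subvariety with $\dim Z<\dim S$. If $\mcl U\subset S(\Cp)$ is open and non-empty, then there is a finite extension $F/\Qp$ such that $\mcl U$ contains a non-empty open subset of $S(F)$ which is disjoint from $H(Z)$.
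\end{Cor}
\begin{proof}
The set $\mcl U$ meets $S(L)$ for some $L$ as in theorem \ref{full}. It therefore contains a non-empty open subset of $S(L)$ disjoint from $H(Z)$, and this subset has a point over a finite extension $F\subset L$ of $\Qp$.
\end{proof}

\end{document}
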